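\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}
\def\M{\mathrm M}\def\d{\mathrm d}\def\e{\mathrm e}
\def\eps{\varepsilon}\def\ind{\mathbf 1}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[The necessity of lacunarity]{The maximal directional Hilbert transform\\
and the necessity of lacunarity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The maximal Hilbert transform along $N$ directions of a set $\Omega\subset S^{n-1}$
is shown to have $L^p$ norm $O(\sqrt{\log N})$, $1<p<\infty$, as soon as the
directional maximal operator $\M_\Omega$ satisfies one Tauberian inequality.
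We prove that this inequality forces $\Omega$ to be a finite union of lacunary
sets of finite order, which answers a question of Parcet and Rogers in every
dimension. For H\"ormander--Mikhlin multipliers depending on the direction, the
$\sqrt{\log N}$ bound holds if and only if $\Omega$ is lacunary. When $n\geq3$,
lacunarity of all planar shadows does not suffice.

The proofs rest on a dichotomy between lacunary dissections and binary trees of
linear forms, and on a critical branching process attached to such trees.
\end{abstract}
\maketitle

\section{Introduction}

Let $n\geq2$. For a finite set $O\subset S^{n-1}$ consider
\[
H_Of(x)=\max_{\omega\in O}\Big|\mathrm{p.v.}\int_\R f(x+t\omega)\frac{\d t}t\Big|,
\qquad
\M_Of(x)=\max_{\omega\in O}\sup_{r>0}\frac1{2r}\int_{-r}^r|f(x+t\omega)|\,\d t .
\]
We write $\|\cdot\|_p$ also for operator norms on $L^p(\R^n)$. For infinite
$\Omega$ we let $\|\M_\Omega\|_p$ be the supremum of $\|\M_O\|_p$ over finite
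$O\subset\Omega$.

Di Plinio and Parissis \cite{DPP3} proved that $\|H_O\|_p\lesssim\sqrt{\log\#O}$
when $O$ is taken from a finite order lacunary subset of $S^2$. Together with
Accomazzo they extended this to all dimensions \cite{ADP}. In our first theorem
nothing is assumed about the structure of the directions.

\begin{theorem}\label{th:main}
Let $\Omega\subset S^{n-1}$ be any set. Suppose that
\begin{equation}\label{eq:taub}
\big|\{\M_O\ind_E\geq\tfrac12\}\big|\leq K|E|
\end{equation}
for all finite $O\subset\Omega$ and all measurable $E\subset\R^n$. Then for
$1<p<\infty$ and $N\geq2$
\[
\sup_{O\subset\Omega,\ \#O\leq N}\|H_O\|_p\leq C(n,p,K)\sqrt{\log N}.
\]
\end{theorem}

Condition \eqref{eq:taub} holds with $K=2^q\|\M_\Omega\|_q^q$ for any finite $q$.
Under the hypothesis $\|\M_\Omega\|_p<\infty$, the bound previously available was
of order $\log N$ \cite[Corollary 4.1]{PR}. The order $\sqrt{\log N}$ cannot be
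lowered for any infinite $\Omega$, by the results of Karagulyan \cite{Kar} and
of {\L}aba, Marinelli and Pramanik \cite{LMP}.

The upper bound of \cite{ADP} covers more general operators, and for these we
determine exactly when it holds. Call a family $(m_\omega)_{\omega\in\Omega}$ of
smooth functions on $\R\setminus\{0\}$ \emph{admissible} if
$\sup_\omega\sup_{s\neq0}|s|^k|m_\omega^{(k)}(s)|<\infty$ for each $k\geq0$. Put
\[
T_Of(x)=\max_{\omega\in O}\Big|\int_{\R^n}m_\omega(\xi\cdot\omega)\widehat f(\xi)
\e^{2\pi ix\cdot\xi}\,\d\xi\Big| .
\]
A set is called \emph{lacunary} if it is a finite union of lacunary sets of
finite order in the sense of Parcet and Rogers; see Definition \ref{def:lac}.

\begin{theorem}\label{th:equiv}
Let $\Omega\subset S^{n-1}$ and $1<p<\infty$. The following are equivalent.
\begin{enumerate}
\item[(i)] $\Omega$ is lacunary.
\item[(ii)] $\|\M_\Omega\|_p<\infty$.
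\item[(iii)] \eqref{eq:taub} holds for some $K$.
\item[(iv)] For every admissible family,
$\sup_{O\subset\Omega,\,\#O\leq N}\|T_O\|_p=O(\sqrt{\log N})$.
\end{enumerate}
If these fail, there is an admissible family such that for all $N\geq16$
\begin{equation}\label{eq:gap}
\sup_{O\subset\Omega,\ \#O\leq N}\|T_O\|_p\geq c_p\sqrt{\log N}\,(\log\log N)^{1/p}.
\end{equation}
\end{theorem}

That (i) implies the other conditions is known \cite{PR,ADP}, and we quote it.
The converse implications are our contribution. Theorem \ref{th:main} follows
from \cite{ADP} and a quantitative form of (iii)$\Rightarrow$(i), so the sets it
covers turn out to be precisely the lacunary ones. We do not decide whether the
$\sqrt{\log N}$ bound for the Hilbert transform alone implies (i): the symbols
used for \eqref{eq:gap} vary with the direction.

\subsection{Sets of directions with bounded maximal operator}
Sufficient conditions of lacunary type for (ii) are due to Nagel, Stein and
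Wainger \cite{NSW}, Sj\"ogren and Sj\"olin \cite{SS}, and Carbery \cite{Car}.
They were unified by Parcet and Rogers \cite{PR}. In the plane the necessity of
lacunarity was asserted by Bateman \cite{Bat}. Hagelstein, Radillo-Murguia and
Stokolos \cite{HRS} found a gap in the argument, and a corrected planar theorem
has recently been given by Kroc, Lee and Pramanik \cite{KLP}; see also the survey
\cite{Survey}. We use none of these necessity results.

Write $\mathsf{Lac}(n)$ and $\mathsf{Max}_p(n)$ for the classes defined by (i) and
(ii). The \emph{shadow} of $\Omega$ on a two-dimensional subspace is the
normalized orthogonal projection of $\Omega$ onto it. Let $\mathsf{Lsh}(n)$ be the
class of sets whose shadows are all lacunary, with a uniform bound on the order
and on the number of pieces. Theorem C of \cite{PR} states that
\[
\mathsf{Lac}(n)\subset\mathsf{Max}_p(n)\subset\mathsf{Lsh}(n).
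\]
It also describes $\mathsf{Max}_p(n)$ by a condition that itself involves $L^p$
norms of maximal operators. For $n\geq3$, Parcet and Rogers leave open whether
the first inclusion is an equality, and even whether $\mathsf{Max}_p(n)$ depends
on $p$. Theorem \ref{th:equiv} settles both points. They also suggest that the
three classes might coincide, and a notion of lacunarity based on projections is
studied in \cite{KP}. However, the second inclusion is strict.

\begin{theorem}\label{th:shadow}
For $n\geq3$ there is a countable set in $\mathsf{Lsh}(n)$ for which all the
conditions of Theorem \ref{th:equiv} fail, for every $1<p<\infty$.
\end{theorem}

\subsection{Techniques of proof}
We replace Bateman's splitting number by the depth of binary trees whose nodes
are linear forms. These are a version of the mistake trees of Littlestone
\cite{Lit}. The forms need not lie in a common two-dimensional space, so the
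trees detect more than the shadows do.

If there are no deep trees, we construct a dissection one coordinate at a time.
The coefficients of each new coordinate are found by Helly's theorem for
intervals. Orthonormality is restored at the end by the Gram--Schmidt process
with pivoting \cite{BG}.

A deep tree, on the other hand, maps $\R^n$ to a torus of large dimension, where
the tubes of a Kakeya configuration are counted by a critical branching process.
This is a form of the percolation argument of Bateman and Katz \cite{BK}. The
tubes are periodic, so their overlap persists at all large scales. We can
therefore combine it with the example of Christ, Grafakos, Honz\'ik and Seeger
\cite{CGHS} for maxima of one-dimensional multipliers, which gives the product
in \eqref{eq:gap}.

\subsection{Plan of the article}
Section \ref{sec:def} fixes the definitions and states the results we quote.
Section \ref{sec:structure} proves that sets without deep trees are lacunary.
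Section \ref{sec:model} derives lower bounds from trees and completes the proofs
of Theorems \ref{th:main} and \ref{th:equiv}. Section \ref{sec:cex} proves
Theorem \ref{th:shadow}.

\section{Lacunary sets: definitions and notation}\label{sec:def}

\subsection{Dissections}
Let $A$ be a set of directions in a subspace with orthonormal basis
$e_1,\dots,e_d$. For $\sigma=(j,k)$, $j<k$, and $\ell\in\Z$, the \emph{sectors} of
$A$ are
\[
A_{\sigma,\ell}=\Big\{\omega\in A:\ 2^{-\ell-1}<
\frac{|\omega\cdot e_k|}{|\omega\cdot e_j|}\leq2^{-\ell}\Big\},
\qquad A_{\sigma,\infty}=A\cap(e_j^\perp\cup e_k^\perp).
\]
For each $\sigma$ they form a partition of $A$.

\begin{definition}[\cite{PR}]\label{def:lac}
A set with at most one direction is lacunary of order $0$. A set $A$ is lacunary
of order at most $L$ if, for some orthonormal basis of $\mathrm{span}(A)$, all its
sectors are lacunary of order at most $L-1$.
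\end{definition}

In \cite{PR} other lacunary sequences may replace $2^{-\ell}$. Since (ii) holds in
that generality, Theorem \ref{th:equiv} shows that the class of finite unions is
the same.

\begin{theorem}\label{th:known}
Let $\Omega\subset S^{n-1}$ be lacunary of order at most $L$ and let $1<p<\infty$.
\begin{enumerate}
\item[(a)] \textup{(\cite[Theorems A and C]{PR})} $\|\M_\Omega\|_p<\infty$.
\item[(b)] \textup{(\cite{ADP}, main theorem and the remark following it)} If
$O\subset\Omega$, $\#O\leq N$ and $N\geq2$, then
$\|H_O\|_p\leq C(n,p,L)\sqrt{\log N}$. The same holds for $T_O$, with a constant
depending also on the admissible family.
\end{enumerate}
\end{theorem}

\subsection{Complexity}
We need a version of the order that behaves well under subsets and unions.
Let $V$ be a subspace of $\R^n$ and $A\subset S^{n-1}\cap V$. Declare
$\kappa_V(A)=0$ if $\#A\leq1$. Declare $\kappa_V(A)\leq L+1$ in either of two cases:
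\begin{itemize}
\item $A$ is the union of two sets with $\kappa_V\leq L$;
\item $A$ lies in a subspace of $V$ of dimension at least two, and for some
orthonormal basis of that subspace all the sectors of $A$ have $\kappa_V\leq L$.
\end{itemize}
The \emph{complexity} $\kappa_V(A)$ is the least value so obtained, or $\infty$ if
there is none. It is monotone in $A$, it does not increase when $V$ is enlarged,
and
\begin{equation}\label{eq:union}
\kappa_V(A_1\cup\dots\cup A_m)\leq m+\max_i\kappa_V(A_i).
\end{equation}

\begin{lemma}\label{lem:strict}
Suppose that $\kappa_V(\Omega\cap V)\leq L$ for every subspace $V$ of $\R^n$. Then
$\Omega$ is a union of at most $R$ lacunary sets of order at most $R$, where
$R=R(n,L)$.
\end{lemma}

\begin{proof}
A \emph{scheme} for $A$ is a rooted tree of subsets of $A$, of finite depth and
with root $A$, of the following kind. Each leaf has at most one point. Each inner
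node carries a subspace of dimension at least two containing it, together with an
orthonormal basis, and its children are its sectors. Schemes restrict to subsets.
If every nonempty inner node spans its subspace, then $A$ is lacunary of order at
most the depth.

We first claim that a set with $\kappa_V\leq L$ is a union of at most $R_L$ sets
having schemes of depth at most $L$ that use only subspaces of $V$. This follows by
induction on $L$. A union of two sets doubles the number of pieces. For a
dissection, colour each sector by its $R_{L-1}$ pieces, and group the points
according to their lists of at most $n^2$ colours.

It remains to arrange the spanning condition. The \emph{type} of a node is the
sequence of pairs $\sigma$ leading to it. Nodes of the same type are disjoint. Fix
$Q$ larger than the number of types of length at most $L$. The \emph{weight} of a
scheme is $\sum_\pi Q^{d(\pi)}$. Here $\pi$ runs over the types of inner nodes, and
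$d(\pi)$ is the largest dimension carried by an inner node of type $\pi$. The weight
bounds the depth and the number of such types. It is at most $Q^{n+1}$ for the
schemes just obtained. We argue by induction on the weight, weight zero being
trivial.

Let $A\subset\Omega$ have a scheme. Suppose that the remaining points of some inner
node form a nonempty set which does not span its subspace. Remove these points from
$A$ and label them with the type of the node. Repeat this, transfinitely if
necessary, until no such node is left. The points that survive form a lacunary set
of order at most the depth.

Each node is used at most once. Hence the set $A_\pi$ of points labelled $\pi$ meets
each inner node of type $\pi$ in a proper subspace of the subspace carried there.
Apply the hypothesis and the claim in these smaller subspaces. This splits $A_\pi$
into $R_L$ sets, for each of which we can graft new schemes at all the inner nodes
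of type $\pi$. The type $\pi$ and its extensions are thereby replaced by fewer than
$Q$ types of dimension less than $d(\pi)$. The weight has decreased, and the
induction hypothesis applies.
\end{proof}

\section{Trees of linear forms and the structure theorem}\label{sec:structure}

For binary words we write $w\prec b$ if $w$ is a proper prefix of $b$, possibly
empty. In that case $b(w)$ is the digit of $b$ that follows $w$.

\begin{definition}
Let $0<\eps<\frac12$ and let $\eta$ be a linear form. An \emph{$(\eps,h)$-tree in $A$
over $\eta$} consists of directions $\omega_b\in A\setminus\ker\eta$,
$b\in\{0,1\}^h$, and linear forms $\zeta_w$, indexed by the words of length less than
$h$, such that
\begin{equation}\label{eq:tree}
\Big|\frac{\zeta_w(\omega_b)}{\eta(\omega_b)}-b(w)\Big|\leq\eps
\qquad\text{whenever }w\prec b .
\end{equation}
\end{definition}

The directions of a tree are distinct. A tree contains trees of every smaller depth.

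\begin{theorem}\label{th:structure}
If $\Omega\subset S^{n-1}$ contains no $(\eps,h)$-tree over any form, then $\Omega$ is
a union of at most $R$ lacunary sets of order at most $R$, where $R=R(n,\eps,h)$.
\end{theorem}

Throughout this section $\kappa=\kappa_{\R^n}$ and $\eps$ is fixed. For a set $A$ and
an integer $L$ we use the following three conditions. Each passes to subsets of $A$
and to larger values of $L$.
\begin{itemize}
\item $A$ has \emph{$L$-small sections} if $\kappa(A\cap\ker\eta)\leq L$ for every form
$\eta\neq0$.
\item The forms $\eta_1,\dots,\eta_k$ have \emph{$L$-small shells} on $A$ if they are
linearly independent and every \emph{shell}
\[
\{\omega\in A:\ 0<a|\eta_j(\omega)|\leq|\eta_i(\omega)|\leq2a|\eta_j(\omega)|\},
\qquad i\neq j,\ a>0,
\]
has $\kappa\leq L$.
\item $A$ is \emph{$L$-unsplit over $\eta$} if, for every form $\psi$, at least one of
the two sets
\begin{equation}\label{eq:split}
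A^i(\psi,\eta)=\{\omega\in A\setminus\ker\eta:\ |\psi(\omega)/\eta(\omega)-i|\leq\eps\},
\qquad i=0,1,
\end{equation}
has $\kappa\leq L$.
\end{itemize}

The first lemma shows that the basis of a dissection need not be orthonormal.

\begin{lemma}\label{lem:orth}
If $A$ has $L$-small sections and $\eta_1,\dots,\eta_n$ have $L$-small shells on $A$,
then $\kappa(A)\leq L+C(n)$.
\end{lemma}

\begin{proof}
Identify forms with vectors. For a permutation $\pi$ let
$e_j^\pi=\sum_{i\leq j}a^\pi_{ji}\eta_{\pi(i)}$ be the Gram--Schmidt basis of
$\eta_{\pi(1)},\dots,\eta_{\pi(n)}$. Let $X$ be the set of $\omega\in A$ at which some
$\eta_i$ vanishes, or at which
\[
2^{-n-1}\leq\frac{|a^\pi_{ji}\eta_{\pi(i)}(\omega)|}{|a^\pi_{jj}\eta_{\pi(j)}(\omega)|}
\leq2^{n+1}\qquad\text{for some $\pi$ and some }i<j .
\]
This set is covered by $C(n)$ shells and sections.

Fix $\omega\in A\setminus X$ and put $v_i=\eta_i/|\eta_i(\omega)|$. Choose $\pi$ greedily:
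$v_{\pi(j)}$ is a vector whose distance $d_j$ from the span of
$v_{\pi(1)},\dots,v_{\pi(j-1)}$ is largest. Then
$v_{\pi(i)}=\sum_{j\leq i}u_{ij}d_je^\pi_j$ with $u_{ii}=1$ and $|u_{ij}|\leq1$. Inverting
this triangular system gives
\[
d_je_j^\pi=v_{\pi(j)}+\sum_{i<j}u'_{ji}v_{\pi(i)},\qquad|u'_{ji}|\leq2^n .
\]
Since $|v_i(\omega)|=1$, the ratios in the definition of $X$ are at most $2^n$ for this
$\pi$. As $\omega\notin X$, they are less than $2^{-n-1}\leq1/(2n)$. Therefore
\begin{equation}\label{eq:dom}
\tfrac12|a^\pi_{jj}\eta_{\pi(j)}(\omega)|\leq|e^\pi_j\cdot\omega|
\leq\tfrac32|a^\pi_{jj}\eta_{\pi(j)}(\omega)|,\qquad1\leq j\leq n .
\end{equation}

Let $A_\pi$ be the set of $\omega\in A\setminus X$ satisfying \eqref{eq:dom}. In the basis
$e^\pi$, each sector of $A_\pi$ with finite index is covered by five shells, and those with
infinite index are empty. Hence $\kappa(A_\pi)\leq L+6$. Since
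$A=X\cup\bigcup_\pi A_\pi$, the lemma follows from \eqref{eq:union}.
\end{proof}

The next lemma produces a new coordinate and is the main step.

\begin{lemma}\label{lem:helly}
Let $1\leq k<n$. Suppose that $A$ has $L$-small sections, that $\eta_1,\dots,\eta_k$ have
$L$-small shells on $A$, and that $A$ is $L$-unsplit over each $\eta_j$. Then there is a
form $\eta_{k+1}$ such that $\eta_1,\dots,\eta_{k+1}$ have $(L+C)$-small shells on $A$,
where $C=C(n,\eps)$.
\end{lemma}

\begin{proof}
Let $\delta=\eps/n$ and fix a form $\zeta$ outside the span of the $\eta_i$. For $c\in\R^k$,
$1\leq j\leq k$ and $r>0$ put
\[
\zeta_c=\zeta-\sum_{i\leq k}c_i\eta_i,\qquad
A(c,j,r)=\{\omega\in A:\ |\zeta_c(\omega)|\leq\delta r|\eta_j(\omega)|\}.
\]
Call $(c,r)$ \emph{$j$-heavy} if $\kappa(A(c,j,r))>L+C_1$, where $C_1=C_1(n,\eps)$ is large.
We claim that
\begin{equation}\label{eq:helly}
|c_j-c_j'|\leq r+r'\qquad\text{if $(c,r)$ and $(c',r')$ are both $j$-heavy.}
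\end{equation}

Suppose not. Let $J=\{i:c_i\neq c_i'\}$, which contains $j$, and let
$\lambda_i=(c_i-c_i')\eta_i$ for $i\in J$. Then $\zeta_{c'}=\zeta_c+\sum_{i\in J}\lambda_i$, and
\begin{equation}\label{eq:err}
|\zeta_c|\leq\delta|\lambda_j|\ \text{ on }A(c,j,r),\qquad
|\zeta_{c'}|\leq\delta|\lambda_j|\ \text{ on }A(c',j,r').
\end{equation}
Discard from $A$ the points where some $\lambda_i$ vanishes, or where
$\delta\leq|\lambda_i/\lambda_{i'}|\leq1/\delta$ for some $i\neq i'$. They are covered by
$C(n,\eps)$ sections and shells. Divide the remaining points into at most $k!$ classes
according to the order of the numbers $|\lambda_i|$.

If $C_1$ is large, \eqref{eq:union} gives sets $B\subset A(c,j,r)$ and
$B'\subset A(c',j,r')$, each contained in one class, with $\kappa(B),\kappa(B')>L$. Thus there
are total orders $<_B$ and $<_{B'}$ on $J$ such that $|\lambda_i|\leq\delta|\lambda_{i'}|$ on
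$B$ whenever $i<_Bi'$, and likewise for $B'$.

Among the indices that are at least $j$ in both orders, let $m$ be the largest for $<_B$. Then
no index exceeds $m$ in both orders. Define
\[
\psi=\zeta_{c'}-\sum_{i>_Bm}\lambda_i=\zeta_c+\lambda_m+\sum_{i<_Bm}\lambda_i .
\]
We have $|\lambda_j|\leq|\lambda_m|$ on $B\cup B'$. The second expression for $\psi$ and
\eqref{eq:err} give $|\psi-\lambda_m|\leq k\delta|\lambda_m|$ on $B$. Every $i>_Bm$ satisfies
$i<_{B'}m$, so the first expression gives $|\psi|\leq k\delta|\lambda_m|$ on $B'$. Consequently,
with $\psi'=\psi/(c_m-c_m')$,
\[
B\subset A^1(\psi',\eta_m),\qquad B'\subset A^0(\psi',\eta_m).
\]
This is impossible, since $A$ is $L$-unsplit over $\eta_m$. We have proved \eqref{eq:helly}.

For fixed $j$, the compact intervals $[c_j-r,c_j+r]$ given by the $j$-heavy pairs intersect
pairwise. So they have a common point $c_j^*$, which we choose arbitrarily if there is no
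$j$-heavy pair. Put $c^*=(c_1^*,\dots,c_k^*)$ and $\eta_{k+1}=\zeta_{c^*}$.

Let $a\neq0$, and let $c$ be obtained from $c^*$ by adding $a$ to the $j$-th entry. The pair
$(c,|a|/2)$ is not $j$-heavy, because its interval misses $c_j^*$. In other words,
\[
\kappa\big(\{\omega\in A:\ |\eta_{k+1}(\omega)-a\eta_j(\omega)|
\leq\tfrac12\delta|a\eta_j(\omega)|\}\big)\leq L+C_1 .
\]
Each shell of the pair $\eta_{k+1},\eta_j$ is covered by $O(1/\delta)$ such sets, and
\eqref{eq:union} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:structure}]
The hypothesis is inherited by $\Omega\cap V$ within any subspace $V$, since forms on $V$
extend to $\R^n$. By Lemma \ref{lem:strict} it is therefore enough to bound $\kappa(\Omega)$ in
terms of $n,\eps,h$. We use induction on $n$, the case $n=1$ being trivial. We may thus assume
that $\Omega$ has $L_0$-small sections, with $L_0=L_0(n,\eps,h)$.

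We prove the following statement by downward induction on $k=n,\dots,1$.

\smallskip
\noindent$(P_k)$ \emph{There is $D_k=D_k(n,\eps,h)$ with this property. Let $L\geq L_0$ and
$A\subset\Omega$. If $\eta_1,\dots,\eta_k$ have $L$-small shells on $A$, and $A$ is $L$-unsplit
over $\eta_1,\dots,\eta_{k-1}$, then $\kappa(A)\leq L+D_k$.}
\smallskip

Lemma \ref{lem:orth} gives $(P_n)$. Assume $(P_{k+1})$, let $A$ be as in $(P_k)$, and put
$D=C+D_{k+1}$ with $C$ from Lemma \ref{lem:helly}. We claim that for every $r\geq0$
\begin{equation}\label{eq:rank}
\kappa(B)\leq L+rD\quad\text{if $B\subset A$ contains no $(\eps,r)$-tree over $\eta_k$.}
\end{equation}
For $r=0$ such a set lies in $\ker\eta_k$, and the claim holds.

Suppose that \eqref{eq:rank} holds for $r$, and that $B$ contains no $(\eps,r+1)$-tree over
$\eta_k$. Let $\psi$ be any form. If both $B^0(\psi,\eta_k)$ and $B^1(\psi,\eta_k)$ contained
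$(\eps,r)$-trees over $\eta_k$, we could join them under the root $\psi$ to get a tree of depth
$r+1$. So one of them contains none, and $B$ is $(L+rD)$-unsplit over $\eta_k$. Lemma
\ref{lem:helly} now applies to $B$ at level $L+rD$. Then $(P_{k+1})$, at level $L+rD+C$, gives
$\kappa(B)\leq L+(r+1)D$. This proves \eqref{eq:rank}.

Taking $r=h$ and $B=A$ gives $(P_k)$ with $D_k=hD$. Finally, the hypotheses of $(P_1)$ hold for
any $\eta_1\neq0$. Hence $\kappa(\Omega)\leq L_0+D_1$.
\end{proof}

\section{A model on the torus and proofs of the main theorems}\label{sec:model}

\subsection{Tubes and a branching process}
Fix $h\geq2$. Let $W$ be the set of binary words of length less than $h$, and let
$G=\T^W\times\T$, where $\T=\R/\Z$. Points of $G$ are written $(\theta,t)$, and $\tau=\tau(t)$
is the distance from $t$ to $\Z$. With $I_0=[0,\frac12)$ and $I_1=[\frac12,1)$, define
\[
P_b=\{(\theta,t):\ \theta_w-b(w)t\in I_{b(w)}\text{ for all }w\prec b\},\qquad
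Z=\sum_{b\in\{0,1\}^h}\ind_{P_b}.
\]
Each slice of $P_b$ at fixed $t$ has measure $2^{-h}$. Put $a(t)=(1+\tau h)^{-1}$.

\begin{lemma}\label{lem:branch}
For each $t\in\T$ and $1\leq r<\infty$,
\[
\frac1{1+2\tau h}\leq|\{\theta:Z(\theta,t)>0\}|\leq a(t),\qquad
\int_{\T^W}\big(a(t)Z(\theta,t)\big)^r\,\d\theta\leq C_r\,a(t).
\]
\end{lemma}

\begin{proof}
Let a word $w$ have the child $w0$ when $\theta_w\in I_0$, and the child $w1$ when
$\theta_w-t\in I_1$. The number of children is $0$, $1$ or $2$, with probabilities $\tau$,
$1-2\tau$ and $\tau$, independently for different $w$. Thus $Z=Z_h$, where $Z_k$ is a
Galton--Watson process with generating function $z+\tau(z-1)^2$. The quantities
$y_k=\mathbb E(1+s)^{Z_k}-1$ satisfy $y_0=s$ and $y_{k+1}=y_k+\tau y_k^2$, that is,
\[
\frac1{y_{k+1}}=\frac1{y_k}-\frac\tau{1+\tau y_k}.
\]
For $s=-1$, the number $-y_k$ is the probability that $Z_k>0$. The last fraction then lies in
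$[\tau,2\tau]$, which gives the first assertion.

For $s=a/2$ we get $1/y_h\geq2/a-\tau h\geq1/a$. Since $1+a/2\geq\e^{a/3}$, it follows that
$\mathbb E(\e^{aZ/3}-1)\leq a$. Now use $x^r\leq C_r(\e^{x/3}-1)$ for $x\geq0$.
\end{proof}

Let $F=\{Z>0\}$, $E=F\cap\{\tau\geq\frac14\}$ and $\rho=\int_\T a$. Integration in $t$ gives
\begin{equation}\label{eq:sizes}
|F|\geq\frac{\log(1+h)}h,\qquad|E|\leq\frac2h,\qquad
\rho=\frac2h\log\Big(1+\frac h2\Big),\qquad\|aZ\|_{L^r(G)}^r\leq C_r\rho .
\end{equation}

\subsection{Lower bounds from trees}
A tree over $\eta$ of depth at least $h$ defines a homomorphism
\[
\Phi:\R^n\to G,\qquad\Phi(x)=\big((\zeta_w(x))_{w\in W},\,\eta(x)\big).
\]

\begin{proposition}\label{prop:taub}
If $\Omega$ satisfies \eqref{eq:taub} and contains an $(\eps,h)$-tree with $\eps=1/(8h^2)$, then
$\log(1+h)\leq3K$.
\end{proposition}

\begin{proof}
Let $O$ be the set of directions of the tree and put $u_b=\omega_b/\eta(\omega_b)$. Define $P_b^+$
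like $P_b$, with $I_0$ and $I_1$ enlarged by $\eps$ on both sides. Let
$E^+=\{\tau\geq\frac14\}\cap\bigcup_bP_b^+$. Then
\[
|E^+|\leq|E|+\sum_b|P_b^+\setminus P_b|\leq\frac2h+(1+4\eps)^h-1\leq\frac3h .
\]
If $z\in P_b$ and $|s|\leq\frac12$, then $z+\Phi(su_b)\in P_b^+$ by \eqref{eq:tree}. As $s$ varies,
the last coordinate of this point goes once around $\T$. So the point lies in $E^+$ for half of
the values of $s$.

Put $R_0=\max_b|u_b|$ and $E_{z,R}=\{x:|x|<R+R_0,\ z+\Phi(x)\in E^+\}$. We have shown that
$\M_O\ind_{E_{z,R}}(x)\geq\frac12$ whenever $|x|<R$ and $z+\Phi(x)\in F$. Apply \eqref{eq:taub} and
integrate over $z\in G$ to get $R^n|F|\leq K(R+R_0)^n|E^+|$. Let $R\to\infty$ and use
\eqref{eq:sizes}.
\end{proof}

\begin{proposition}\label{prop:mult}
For each $h\geq2$ there is $\eps_h>0$ with the following property. If $O$ is the set of the $4^h$
directions of an $(\eps_h,2h)$-tree, there are symbols $m_\omega$, $\omega\in O$, such that
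$|s|^k|m_\omega^{(k)}(s)|\leq C_k$ with absolute constants $C_k$, and
\[
\|T_O\|_p\geq c_p\sqrt h\,(\log h)^{1/p},\qquad1<p<\infty .
\]
\end{proposition}

\begin{proof}
Consider an $(\eps,2h)$-tree. Write its leaves as $bc$ with $b,c\in\{0,1\}^h$, and put
$u_{bc}=\omega_{bc}/\eta(\omega_{bc})$. Fix a smooth $\beta:\R\to[0,1]$, compactly supported in
$(\frac12,2)$, with $\beta(1)=1$. Define
\[
\mu_c(s)=\sum_{i=1}^h(-1)^{c_i}\beta(4^is),\qquad
m_{\omega_{bc}}(s)=\mu_c\big(s/\eta(\omega_{bc})\big).
\]
The derivative bounds are clear. Since $\mu_c$ is supported in $(0,\frac12)$,
\begin{equation}\label{eq:mu}
\mu_c(\nu+4^{-i})=(-1)^{c_i}\ind_{\{\nu=0\}},\qquad\nu\in\Z,\ 1\leq i\leq h.
\end{equation}

Let $\R^n$ act on $G\times\T^h$ by translation through
$\Psi(x)=(\Phi(x),(4^{-i}\eta(x))_{i\leq h})$, and put
\[
S_{bc}f(z)=\int_\R f\big(z-\Psi(su_{bc})\big)\,\check\mu_c(s)\,\d s .
\]
These are finitely many transferred convolutions with finite measures. By Calder\'on's
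transference principle \cite{Cal}, the norm of $f\mapsto\max_{b,c}|S_{bc}f|$ on
$L^p(G\times\T^h)$ is at most $\|T_O\|_p$.

Denote by $y$ the variable of $\T^h$, and let $\chi_c$ be the indicator of the set where
$(-1)^{c_i}\cos2\pi y_i>0$ for all $i$. We test on
\[
f=\ind_E(\theta,t)\sum_{i=1}^h\e^{2\pi\mathrm iy_i},\qquad g_b=a\ind_{P_b},\qquad
\Lambda=\sum_{b,c}\int_{G\times\T^h}(S_{bc}f)\,g_b\,\chi_c .
\]
We have $\sum_{b,c}g_b\chi_c=aZ$ almost everywhere. H\"older's and Khintchine's inequalities and
\eqref{eq:sizes} give
\begin{equation}\label{eq:upper}
|\Lambda|\leq\|T_O\|_p\|f\|_p\|aZ\|_{p'}\leq C_p\|T_O\|_p\,\sqrt h\,h^{-1/p}\rho^{1/p'} .
\end{equation}

To compute $\Lambda$, write the frequencies of $G$ as $k=((k_w)_{w\in W},k_*)$. Parseval's identity
gives
\[
\Lambda=\sum_{b,c}\sum_{i=1}^h\Big(\int_{\T^h}\e^{2\pi\mathrm iy_i}\chi_c\Big)
\sum_k\mu_c\Big(k_*+\sum_wk_w\zeta_w(u_{bc})+4^{-i}\Big)
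\widehat{\ind_E}(k)\overline{\widehat{g_b}(k)} .
\]
The function $g_b$ depends only on $t$ and on the $\theta_w$ with $w\prec b$. So only those $k$ with
$k_w=0$ for $w\not\prec b$ contribute. For them, by \eqref{eq:tree}, the number
$k_*+\sum_wk_w\zeta_w(u_{bc})$ is within $\eps\sum_w|k_w|$ of the integer
\[
\nu_b(k)=k_*+\sum_{w\prec b}k_w\,b(w).
\]
By \eqref{eq:mu} and dominated convergence, the sum over $k$ tends as $\eps\to0$, uniformly over all
trees, to
\[
(-1)^{c_i}\sum_{\nu_b(k)=0}\widehat{\ind_E}(k)\overline{\widehat{g_b}(k)} .
\]
The projection of $g_b$ onto the frequencies with $\nu_b(k)=0$ is its average along the periodic flow
that moves $t$ with speed $1$ and each $\theta_w$, $w\prec b$, with speed $b(w)$. This flow preserves
$P_b$, so the projection is $\rho\ind_{P_b}$. The last sum is therefore
$\rho|E\cap P_b|=2^{-h-1}\rho$. Moreover
\[
\sum_c(-1)^{c_i}\int_{\T^h}\e^{2\pi\mathrm iy_i}\chi_c=\int_\T|\cos2\pi y|\,\d y=\frac2\pi .
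\]
Hence $\Lambda\to h\rho/\pi$. Choose $\eps_h$ so that $|\Lambda|\geq h\rho/4$ for every
$(\eps_h,2h)$-tree. Then \eqref{eq:upper} yields $\|T_O\|_p\geq c_p\sqrt h\,(h\rho)^{1/p}$, and
$h\rho\geq\log h$.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}
Choose $h\geq2$ with $\log(1+h)>3K$. By Proposition \ref{prop:taub}, $\Omega$ contains no
$(1/(8h^2),h)$-tree. By Theorem \ref{th:structure}, it is a union of at most $R$ lacunary sets of order
at most $R$, with $R=R(n,K)$. Apply Theorem \ref{th:known}(b) to each of them. \qed

\subsection{Proof of Theorem \ref{th:equiv}}
Theorem \ref{th:known} shows that (i) implies (ii) and (iv). Chebyshev's inequality gives
(ii)$\Rightarrow$(iii), and we have just proved (iii)$\Rightarrow$(i).

Suppose that (i) fails. It then fails for $\Omega$ with any finite subset removed. By Theorem
\ref{th:structure} we can successively choose $(\eps_h,2h)$-trees, $h\geq2$, with pairwise disjoint sets
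of directions $O_h\subset\Omega$. Define $m_\omega$ on $O_h$ by Proposition \ref{prop:mult}, and put
$m_\omega=0$ elsewhere. This family is admissible. Taking $h=\lfloor\log_4N\rfloor$ gives
\eqref{eq:gap}, so (iv) fails. \qed

\section{A counterexample with lacunary shadows}\label{sec:cex}

We use coordinates $(x,t,y)$ on $\R^3$ and identify vectors with their directions. For a linear map
$\pi:\R^3\to\R^2$, let $\kappa^\pi(A)$ be the complexity in $\R^2$ of the set of directions of the
nonzero vectors of $\pi A$. We construct a set $\Omega$ such that
\begin{equation}\label{eq:goal}
\sup_\pi\kappa^\pi(\Omega)<\infty,\qquad
\Omega\text{ contains a $(1/h,h)$-tree for every }h\geq3 .
\end{equation}
This proves Theorem \ref{th:shadow}. Indeed, regard $\Omega$ as a subset of $\R^3\subset\R^n$. The first
property and Lemma \ref{lem:strict} give $\Omega\in\mathsf{Lsh}(n)$. The second gives $(\eps,h)$-trees for
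all $\eps$ and $h$, so \eqref{eq:taub} fails by Proposition \ref{prop:taub}.

In this section $C$ is an absolute constant. All our sets consist of vectors $(1,t,y)$ with
\emph{distinct} values $t\in\{4^{-k}:k\geq1\}$. We may assume that $\pi$ has rank two, with kernel spanned
by $q=(q_0,q_1,q_2)$. Lemma \ref{lem:orth} in the plane gives the following rule:
\begin{quote}
$(*)$ if all the shells in $A$ of two independent forms vanishing at $q$ have $\kappa^\pi\leq L$, then
$\kappa^\pi(A)\leq L+C$.
\end{quote}
If $q_0=q_1=0$, then $(*)$ with the forms $x$ and $t$ gives $\kappa^\pi(A)\leq C$. From now on we normalize
$\max(|q_0|,|q_1|)=1$.

\begin{lemma}\label{lem:comb}
\textup{(a)} If $q_2\neq0$ and $|y|\leq|q_2|t/10$ on $A$, then $\kappa^\pi(A)\leq C$.

\textup{(b)} Let $A=\bigcup_jA_j$, with $y\neq0$ on $A$. Suppose that $100|y'|/t'\leq|y|$ whenever
$(1,t,y)\in A_j$, $(1,t',y')\in A_{j'}$ and $j<j'$. Then $\kappa^\pi(A)\leq\sup_j\kappa^\pi(A_j)+C$.
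\end{lemma}

\begin{proof}
(a) The forms $q_2t-q_1y$ and $q_2x-q_0y$ vanish at $q$. On $A$ their ratio lies between $\frac9{11}t$ and
$\frac{11}9t$. Each shell thus contains at most one point, and $(*)$ applies.

(b) The points with $|y|\leq|q_2|t/10$ are covered by (a). By the hypothesis, those with
$|q_2|t/10<|y|<2|q_2|$ all lie in one $A_j$.

It remains to treat the points with $|y|\geq2|q_2|$. Let $\nu$ be one of the forms $\pm x,\pm t$, chosen so
that $\nu(q)=1$. The forms $\mu=y-q_2\nu$ and $\lambda=q_0t-q_1x$ vanish at $q$. On the points in question
$|y|/2\leq|\mu|\leq3|y|/2$. Also $t/2\leq|\lambda|\leq2$ with at most one exception, because the intervals
$(t/2,3t/2)$ are disjoint. Apart from that point,
\[
|y|/4\leq|\mu/\lambda|\leq3|y|/t .
\]
By the hypothesis, each shell of $\mu,\lambda$ then meets only one $A_j$. Conclude by $(*)$ and
\eqref{eq:union}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:goal}]
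Fix $h\geq3$. Choose distinct powers $t_b\leq4^{-h}/(2h)$ of $1/4$, $b\in\{0,1\}^h$, different from those
used for smaller $h$. Let $\delta>0$ be small in terms of $h$ and the $t_b$. For a word $w$ of length at
most $h$ define
\[
\ell_w(x,t)=\sum_{i\leq|w|}w_i\delta^i(x+4^it),\qquad
v_b=(1,t_b,\ell_b(1,t_b)),\qquad\Omega_h=\{v_b:b\in\{0,1\}^h\}.
\]
For $w\prec b$ the form $\zeta_w=\delta^{-|w|-1}(y-\ell_w)$ satisfies
$\zeta_w(v_b)=b(w)(1+4^{|w|+1}t_b)+O(\delta)$. So $\Omega_h$ is a $(1/h,h)$-tree over the form $x$. We also
note that if $b$ and $b'$ first differ in the $j$-th digit, then
\begin{equation}\label{eq:height}
\delta^j/2\leq|(y-\ell_{b'})(v_b)|\leq2\delta^j .
\end{equation}

We show that $\kappa^\pi(\Omega_h)\leq C$. There is at most one $j\geq1$ with $|q_0+4^jq_1|<\frac14$, since
this inequality forces $|q_0|=1$ and $\frac34<4^j|q_1|<\frac54$. If there is such a $j\leq h$, split
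$\Omega_h$ into two parts according to the $j$-th digit, and work within one part.

Put $d_b=(y-\ell_b)(q)$ and let $b^*$ minimize $|d_b|$ in that part. Let $A_j$ consist of those $v_b$ in the
part for which $b$ first differs from $b^*$ in the $j$-th digit. For $v_b\in A_j$,
\[
2|d_b|\geq|d_b-d_{b^*}|\geq\frac{\delta^j}4-\sum_{j<i\leq h}\delta^i(1+4^i)\geq\frac{\delta^j}5 .
\]
Fix $v_b\in A_j$ and use $y-\ell_b$ as third coordinate. The third coordinate of $q$ is then $d_b$, and
$|d_b|\geq\delta^j/10$. All the words occurring in $A_j$ share their first $j$ digits. So by
\eqref{eq:height} the third coordinate is at most $2\delta^{j+1}$ in modulus on $A_j$. For small $\delta$,
Lemma \ref{lem:comb}(a) gives $\kappa^\pi(A_j)\leq C$.

Next use $y-\ell_{b^*}$ as third coordinate. By \eqref{eq:height}, Lemma \ref{lem:comb}(b) applies to
$\bigcup_jA_j$. Adding the point $v_{b^*}$ and the other part, we get $\kappa^\pi(\Omega_h)\leq C$. The choice
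of $\delta$ did not depend on $\pi$.

Finally, let $\Omega_h'$ be the image of $\Omega_h$ under the linear map
$(x,t,y)\mapsto(x,t,\sigma_h(x+y))$, where $\sigma_h>0$. It is still a $(1/h,h)$-tree, and
$\kappa^\pi(\Omega_h')\leq C$ for all $\pi$. Its third coordinates lie in $[\sigma_h,2\sigma_h]$. If $\sigma_h$
decreases fast enough, Lemma \ref{lem:comb}(b) applies to $\Omega=\bigcup_h\Omega_h'$. This proves
\eqref{eq:goal}.
\end{proof}

\end{document}
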